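\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\eps{\varepsilon}
\def\Im{\operatorname{Im}}
\def\<{\langle}
\def\>{\rangle}
\def\hV{\hat V}

\begin{document}
\title[Polynomial integrals over flat tori]{Polynomial first integrals of natural systems over flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture that a natural mechanical system on a flat torus has no irreducible polynomial first integral of degree greater than two.

Namely, let $H=\frac12|p|^2+V(x)$, where $V$ is a real $C^\infty$ function on a flat torus of any dimension. We show that every first integral polynomial in $p$ is a polynomial in the linear and quadratic integrals that come from an orthogonal splitting of the system.

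We also show that the family $\frac12|p|^2+\eps V(x)$ is integrable in the sense of formal power series in $\eps$ only if the variables separate. Kozlov and Treshchev had proved this for trigonometric polynomials $V$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\TT=\RR^d/\Gamma$ be a flat torus, where $\Gamma$ is an arbitrary lattice in Euclidean space. On $\TT\times\RR^d$ consider the Hamiltonian
\[
H(x,p)=\tfrac12|p|^2+V(x),\qquad V\in C^\infty(\TT,\RR).
\]
Our problem is to find all its \emph{polynomial integrals}. These are the polynomials $F$ in $p$, with coefficients in $C^\infty(\TT,\RR)$, that solve
\begin{equation}\label{integral}
\<p,\nabla_xF\>=\<\nabla V,\nabla_pF\>.
\end{equation}

Some solutions can be read off from the Fourier series of the potential. We normalize the mean of $V$ to be zero and write
\[
V(x)=\sum_{k\in\Gamma^*}\hV_k e^{i\<k,x\>},\qquad
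\Gamma^*=\{k\in\RR^d : \<k,\Gamma\>\subset2\pi\ZZ\}.
\]

\begin{definition}\label{def:blocks}
The \emph{spectrum} of $V$ is $S=\{k:\hV_k\ne0\}$. Join two elements of $S$ by an edge if they are not orthogonal. The connected components $S_1,\dots,S_r$ of this graph are the \emph{blocks} of $V$.
\end{definition}

Different blocks span orthogonal subspaces and do not interact, so the energy of each block is conserved. The components of $p$ orthogonal to $S$ are conserved too. Theorem~\ref{main} below says that these integrals generate all the others.

\bigskip

For $d=2$ this settles the conjecture on the degrees of irreducible integrals (see \cite{DK,DKT}): if there is a polynomial integral independent of $H$, then there is one of degree one or two.

The question goes back to Poincar\'e's theory of uniform integrals \cite[Chapter V]{Poincare}, which asks for first integrals of
\begin{equation}\label{family}
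H_\eps=\tfrac12|p|^2+\eps V(x)
\end{equation}
in the form of power series in $\eps$. By homogeneity, such a series splits into polynomial integrals; see \cite{Kozlov}. Poincar\'e's first-order obstruction excludes complete integrability unless $S$ lies on finitely many lines through the origin. The potentials which pass this test are the difficult ones. The closest earlier results are the following.

\medskip

When $V$ is a \emph{trigonometric polynomial}, Kozlov and Treshchev \cite{KT} proved, in any dimension, that \eqref{family} has a complete set of formal integrals only if $S$ lies on mutually orthogonal lines. Their argument starts from a vertex of the convex hull of $S$, and so it relies on $S$ being finite.

\medskip

When the spectrum is infinite, the results concern mostly \emph{low degrees} and $d=2$. Degrees three and four were studied by Bialy \cite{Bialy} and by Denisova and Kozlov \cite{DK}, and degree four was completed by Denisova, Kozlov and Treshchev \cite{DKT}. Mironov \cite{Mironov} treated degree five for analytic potentials. The paper \cite{DKT} also excludes integrals of all degrees for two interacting particles on a circle in external fields. To our knowledge, the conjecture for general potentials was open from degree six on, even for $d=2$ and analytic $V$.

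\medskip

A related \emph{quantum} problem, on two-dimensional finite-gap potentials, was solved by Feldman, Kn\"orrer and Trubowitz \cite{FKT}. There the one-dimensional finite-gap theory describes the complex singularities of the potential. In our problem nothing is known about them in advance.

\subsection{Notations and the Main Theorem}

Let $P_j$ be the span of $S_j$ for $1\le j\le r$, and let $P_0=S^\perp$. Then $\RR^d$ is the orthogonal sum of $P_0,\dots,P_r$. Denote the projections by $\pi_j$, and put
\[
V_j=\sum_{k\in S_j}\hV_ke^{i\<k,x\>},\qquad H_j=\tfrac12|\pi_jp|^2+V_j,\qquad 1\le j\le r.
\]
The \emph{leading part} of a polynomial in $p$ is its homogeneous part of highest degree. The letters $c$ and $C$ denote positive constants which may change from line to line.

\begin{theorem}\label{main}
Let $V$ be a real $C^\infty$ function on a flat torus. Every polynomial integral of $H$ is a polynomial, with constant coefficients, in $H_1,\dots,H_r$ and the components of $\pi_0p$.
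\end{theorem}

To state the consequence for Poincar\'e's problem we need one more definition.

\begin{definition}
A \emph{formal integral} of \eqref{family} is a formal series $G=\sum_{n\ge0}\eps^nG_n$ such that $\{G,H_\eps\}=0$ at every order in $\eps$. The $G_n$ are $C^\infty$ functions on $\TT\times\{|p|<p_*\}$ for some $p_*>0$, and $G_0$ is real-analytic.
\end{definition}

\begin{theorem}\label{equivalence}
For $V$ as above, the following properties are equivalent.
\begin{itemize}
\item[$(A)$.] The spectrum lies on mutually orthogonal lines through the origin.
\item[$(B)$.] The family $H_\eps$ has $d$ formal integrals whose terms of order zero are functionally independent.
\item[$(C)$.] The Hamiltonian $H$ has $d$ functionally independent polynomial integrals.
\end{itemize}
\end{theorem}

The integrals in $(B)$ and $(C)$ are not assumed to commute.

\subsection{Comments on the proof}

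Our use of resonances resembles that of de la Llave and Saprykina \cite{dlLS}; see also \cite{dlL}. They expand a nonlinear problem over the integrable map $(x,p)\mapsto(x+p,p)$ in a parameter. Its solvability forces certain linear cohomology equations to be solvable, hence certain Fourier coefficients to vanish on resonances. This information, although it comes from real orbits, yields estimates in a complex domain.

A similar mechanism appears twice below. In Section~\ref{sec:cohomology} the integrable system is the free flow, whose time-one map is the map above. The vanishing condition at second order is a quadratic relation between the $\hV_k$. In \cite{dlLS} the gain of regularity concerns the solution, and comes from a Nash--Moser iteration. Here it concerns the potential, and comes directly from the quadratic relation. We find that a non-separable integrable potential must be analytic, and either is entire or has a pole on the boundary of its strip of analyticity.

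In Section~\ref{sec:two} the integrable system is $\frac12|p|^2+v(x_1)$, where $v$ is the part of $V$ that dominates in the complex domain. If $v$ has a pole, we show that the rest of the potential is even about it. If $V$ is entire, we write the resonance condition over this system and show that it fails far from the real torus. Section~\ref{sec:higher} reduces any dimension to $d\le2$ by averaging.

Several ingredients are known. The obstructions in Proposition~\ref{obstructions} belong to classical perturbation theory, and relations of this kind appear in \cite{KT,DK,FKT}. The product in \eqref{lower} is, for trigonometric polynomials, the one behind the theorem of \cite{KT}. The choice of points in Section~\ref{sec:entire} follows Macintyre's version of Wiman--Valiron theory \cite{Mac}. The use of branching in complex time goes back to Kovalevskaya (see \cite{Kozlov}), and Lemma~\ref{reflection} resembles the locus conditions for Schr\"odinger operators in \cite{CFV}. The proofs below do not rely on results from these papers.

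\subsection{Various remarks}

\begin{remark}
The potential has to be both real and regular. If $a_1,a_2,a_3\in\RR^2$ have equal nonzero lengths and zero sum, the complex Toda potential $\sum_je^{i\<a_j,x\>}$ and the singular Sutherland potential $\sum_j\sin^{-2}\<a_j,x\>$ have cubic integrals. We use reality in two ways: poles occur in conjugate pairs, and $V$ grows equally fast in opposite imaginary directions.
\end{remark}

\begin{remark}
Consider $d$ particles on a circle, with arbitrary positive masses and smooth pair potentials $f_{ij}(x_i-x_j)$. Suppose that the pairs with nonconstant $f_{ij}$ form a connected graph on the $d$ particles. Then there is one block and $\dim P_0=1$. By Theorem~\ref{main}, the energy and the total momentum generate all polynomial conservation laws.
\end{remark}

\begin{remark}
Our integrals are conserved on all energy levels. We do not treat polynomial integrals on a single energy level, which is the problem of geodesic flows of non-flat metrics on the torus. In $(B)$ we also use that the domain of the momenta contains the origin.
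\end{remark}

\section{Cohomology equations over the free flow}\label{sec:cohomology}

\subsection{The Fourier coefficient condition}

The basic linear equation is
\begin{equation}\label{cohomology}
\<p,\nabla_xu\>=f,\qquad\text{that is,}\qquad i\<k,p\>\hat u_k(p)=\hat f_k(p).
\end{equation}
If $u$ is polynomial in $p$, it implies
\begin{equation}\tag{FC}\label{FC}
\hat f_k(p)=0\quad\text{whenever}\quad\<k,p\>=0.
\end{equation}
This is the continuous-time form of the Fourier coefficient condition of \cite{dlLS}. There are no small divisors in \eqref{cohomology}:

\begin{lemma}\label{division}
Let $u$ and $f$ take values in fixed finite-dimensional normed spaces of Laurent polynomials in $p$, and satisfy \eqref{cohomology}. Then $|\hat u_k|\le C|k|^{-1}|\hat f_k|$ for all $k\neq0$.
\end{lemma}

\begin{proof}
The product $\<e,p\>w(p)$ is nonzero when $|e|=1$ and $|w|=1$. By compactness, its norm is bounded below.
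\end{proof}

The even and odd parts in $p$ of a solution of \eqref{integral} are solutions. If $F$ has degree $N$ and is even or odd, write $F=\sum_{n\ge0}F_n$, with $F_n$ homogeneous of degree $N-2n$ and $F_n=0$ for $2n>N$. Then $\sum\eps^nF_n$ is an integral of $H_\eps$, and \eqref{integral} reads
\begin{equation}\label{hierarchy}
\<p,\nabla_xF_0\>=0,\qquad \<p,\nabla_xF_{n+1}\>=\<\nabla V,\nabla_pF_n\>\quad(n\ge0).
\end{equation}
By the first equation, the leading part of any polynomial integral is independent of $x$.

The case of one degree of freedom is elementary.

\begin{lemma}\label{onedim}
Let $v$ be a nonconstant smooth real periodic function on $\RR$. Every integral of $h=\frac12p^2+v(x)$ which is polynomial in $p$ is a polynomial in $h$.
\end{lemma}

\begin{proof}
Write the integral as $a(x,h)+p\,b(x,h)$, with $a$ and $b$ polynomial in $h$. For $h>\max v$, both graphs $p=\pm\sqrt{2(h-v)}$ are orbits. Hence $a$ and $(h-v(x))b^2$ do not depend on $x$. The latter is a polynomial in $h$ which vanishes at every value of $v$, so $b=0$.
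\end{proof}

\subsection{The first two obstructions}

From here to the end of Section~\ref{sec:two} we let $d=2$ and make the following assumptions, which will turn out to be incompatible.
\begin{itemize}
\item[(H1)] The spectrum contains two vectors which are neither parallel nor orthogonal.
\item[(H2)] $F$ is an even polynomial integral of degree $N$, and its leading part $F_0$ is not constant on the unit circle.
\end{itemize}
Let $k^\perp$ be the rotation of $k$ by a right angle, and let $a\wedge b=\<a^\perp,b\>$. By (H2), the homogeneous polynomial $\<k,\nabla F_0(k^\perp)\>$ is not zero. Its zero set $Z\subset\RR^2$ is therefore a finite union of lines through the origin.

\begin{proposition}\label{obstructions}
We have $S\subset Z$, and for every $k\in\Gamma^*\setminus Z$
\begin{equation}\label{quadratic}
\sum_{\substack{a,b\in S\\ a+b=k}}\frac{\<a,b\>}{(a\wedge b)^2}\,\hV_a\hV_b=0.
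\end{equation}
\end{proposition}

\begin{proof}
Equation \eqref{hierarchy} with $n=0$ gives
\[
\<b,p\>\hat F_{1,b}(p)=\hV_b\<b,\nabla F_0(p)\>.
\]
Taking $p=b^\perp$ shows that $S\subset Z$.

Now let $k\notin Z$, and apply \eqref{FC} to the equation with $n=1$ at $p=k^\perp$. The mean of $F_1$ does not contribute, because $\hV_k=0$. If $a,b\in S$ and $a+b=k$, then $\<b,p\>=-\<a,p\>=a\wedge b\ne0$. We obtain
\[
\sum_{a+b=k}\hV_a\hV_b\left(\frac{\<a,\nabla^2F_0(p)\,b\>}{\<b,p\>}-\frac{\<a,b\>\<b,\nabla F_0(p)\>}{\<b,p\>^2}\right)=0.
\]
Add the same identity with $a$ and $b$ exchanged. The first terms cancel. The second terms give the sum in \eqref{quadratic} multiplied by $-\<k,\nabla F_0(k^\perp)\>$, which is not zero.
\end{proof}

Let $L_1,\dots,L_m$ be the lines through the origin which meet $S$, and choose unit vectors $e_j\in L_j$. Then
\[
V(x)=\sum_{j=1}^mv_j(\<e_j,x\>),
\]
where the $v_j$ are real, periodic, nonconstant and of zero mean. Put
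\[
\theta=\max_{i\ne j}|\<e_i,e_j\>|<1.
\]
If one of the lines were orthogonal to all the others, (H1) would fail. Hence
\begin{equation}\label{partner}
\text{for each $j$ there is $b\in S\setminus L_j$ with $\<b,e_j\>\ne0$.}
\end{equation}

\subsection{Estimates on the Fourier coefficients of the potential}

We will read \eqref{quadratic} as a linear recurrence with a quadratic right-hand side.

\begin{lemma}\label{recurrence}
Let $T_s$ be finitely many complex numbers, not all zero. Let $w_n\to0$, and put $r_n=\sum_sT_sw_{n+s}$ for $n\ge n_0$. There are $J\ge0$ and $\gamma>0$ such that, for every $q\ge1$,
\[
\sup_{n\ge1}n^q\rho_n|w_n|\le C\Big(1+\sup_{n\ge n_0}n^{q+J}\rho_n|r_n|\Big)
\]
for all weights with $\rho_0=1$ and $\rho_n\le\rho_{n+1}\le e^{\gamma}\rho_n$. The constant $C$ does not depend on the weights.
\end{lemma}

\begin{proof}
A shift of the index only changes $C$. After factoring the characteristic polynomial, it is enough to treat $r_n=w_{n+1}-\zeta w_n$ with $J=1$.

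If $|\zeta|\ge1$, then $w_n\to0$ gives $|w_n|\le\sum_{j\ge n}|r_j|$, and we use that $\rho_j\geq\rho_n$ for $j\ge n$. If $|\zeta|<1$, then
\[
|w_n|\le|\zeta|^{n-n_0}|w_{n_0}|+\sum_{n_0\le j<n}|\zeta|^{n-1-j}|r_j|.
\]
In this case we choose $\gamma$ with $|\zeta|e^\gamma<1$, and use that
$n^q\rho_n\le j^q\rho_j\,(1+n-j)^qe^{\gamma(n-j)}$ for $1\le j\le n$.
\end{proof}

Define the width of analyticity
\[
\sigma=\sup\big\{y\ge0:\ \sup\nolimits_k|\hV_k|e^{y|k|}<\infty\big\}.
\]

\begin{proposition}\label{bootstrap}
We have $\sigma>0$. If $\sigma<\infty$, then one of the functions $v_j$ extends meromorphically to a strip wider than $|\Im z|<\sigma$, and has poles at two points $z_0$, $\bar z_0$ with $\Im z_0=\sigma$.
\end{proposition}

\begin{proof}
\emph{The recurrence.} Fix $j$, a generator $g$ of $\Gamma^*\cap L_j$, and $b$ as in \eqref{partner}. The affine line $b+\RR g$ meets $Z$ in a finite set. So \eqref{quadratic} holds at $k=b+ng$ for all large $n$.

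The pairs in \eqref{quadratic} with a member on $L_j$ are $\{(n+s)g,\ b-sg\}$, where $s$ runs over the finite set for which $b-sg\in S$. Moving all other pairs to the right, we get
\begin{equation}\label{rec}
\sum_sT_sw_{n+s}=r_n,\qquad w_n=\frac{\hV_{ng}}n,\qquad T_s=\frac{2\<g,b-sg\>}{(g\wedge b)^2}\hV_{b-sg}.
\end{equation}
Note that $T_0\ne0$.

The other pairs $\{a,a'\}$ lie on two distinct lines different from $L_j$, and each two lines carry at most one pair. Decompose $g=g'+g''$ along these lines. Then $a=ng'+O(1)$ and $a'=ng''+O(1)$. The vectors $g'$, $g''$ are nonzero and not parallel, so $|g'|+|g''|>|g|$. Hence there is $\kappa>1$ such that, for large $n$,
\begin{equation}\label{rn}
|r_n|\le C\sup\big\{|\hV_a\hV_{a'}|:\ |a|,|a'|\ge cn,\ \ |a|+|a'|\ge\kappa n|g|\big\}.
\end{equation}

\emph{Analyticity.} Choose $J$ and $\gamma$ in Lemma~\ref{recurrence} which serve for all $m$ lines, and let $q=J+2$. For a large integer $n_1$ and for $R\ge0$ put
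\[
\rho(t)=\exp\big(\min(t,R)/n_1\big),\qquad X(R)=\sup_{k}|k|^q\rho(|k|)|\hV_k|.
\]
Since $V$ is smooth, $X(R)$ is finite. It is continuous in $R$. The function $\rho$ is nondecreasing and submultiplicative, so \eqref{rn} gives
\[
n^{q+1+J}\rho(n|g|)|r_n|\le CX(R)^2/n.
\]
For $n\le n_1$ the left-hand side is also bounded independently of $n_1$ and $R$, because $\rho(n|g|)\le e^{|g|}$ and $r_n$ decays faster than any power.

Apply Lemma~\ref{recurrence} on each line, with exponent $q+1$ and $\rho_n=\rho(n|g|)$. Since $|\hV_{-k}|=|\hV_k|$, we obtain
\[
X(R)\le C_0+C_0X(R)^2/n_1,
\]
where $C_0\ge X(0)$ is independent of $n_1$ and $R$. Take $n_1>4C_0^2$. Then $X(R)$ never equals $2C_0$, and by continuity $X(R)<2C_0$ for all $R$. Letting $R\to\infty$ gives $\sigma\ge1/n_1$.

\emph{Poles.} Suppose $\sigma<\infty$. On at least one line, the series $w(\zeta)=\sum_{n\ge1}w_n\zeta^n$ has radius of convergence exactly $e^{\sigma|g|}$. By \eqref{rec}, the product $w(\zeta)\sum_sT_s\zeta^{-s}$ differs from $\sum r_n\zeta^n$ by a Laurent polynomial. By \eqref{rn}, the last series converges for $|\zeta|<e^{\kappa\sigma|g|}$. So $w$ is meromorphic in this larger disc, and it has a pole on its circle of convergence.

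Taking $g=|g|e_j$, the positive frequency part of $v_j(z)$ is $\zeta w'(\zeta)$ at $\zeta=e^{i|g|z}$. It has a pole on $\Im z=-\sigma$, where the negative frequency part is holomorphic. The statement follows from the reality of $v_j$.
\end{proof}

\section{Proof of Theorem~\ref{main} in two degrees of freedom}\label{sec:two}

\subsection{Overview of the proof}

The core of Theorem~\ref{main} is the following statement.

\begin{proposition}\label{twodim}
If $d=2$ and {\rm(H1)} holds, then every polynomial integral is a polynomial in $H$.
\end{proposition}

Suppose this is false, and take an integral of least degree outside $\RR[H]$. We may assume that it is even or odd. Its leading part is not constant on the unit circle, since otherwise we could lower the degree by subtracting a multiple of a power of $H$. Its square then satisfies (H2), and Section~\ref{sec:cohomology} applies. We will reach a contradiction in Section~\ref{sec:poles} if $\sigma<\infty$, and in Section~\ref{sec:entire} if $\sigma=\infty$.

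In each case we single out one line, call it $L_1$, and use orthonormal coordinates with $x_1=\<e_1,x\>$. We write
\begin{gather*}
V=v(x_1)+U(x),\qquad v=v_1,\\
h=\tfrac12p_1^2+v(x_1),\qquad D=p_1\partial_{x_1}-v'(x_1)\partial_{p_1}.
\end{gather*}
Then $Dh=0$, and \eqref{integral} becomes
\begin{equation}\label{split}
(D+p_2\partial_{x_2})F=\<\nabla U,\nabla_pF\>.
\end{equation}
Since $L_1$ is spanned by a vector of $\Gamma^*$, the second components of the vectors of $\Gamma^*$ form a discrete group. Thus functions on $\TT$ are periodic in $x_2$. Their harmonics in this variable are denoted by
\[
G_{[\beta]}=\sum_{k_2=\beta}\hat G_ke^{i\<k,x\>}.
\]
We have $U_{[0]}=0$. Each $U_{[\beta]}$ is a finite sum, with at most one term from each of the lines $L_2,\dots,L_m$.

\subsection{Potentials with poles}\label{sec:poles}

Assume $0<\sigma<\infty$, and let $v=v_1$ be the function given by Proposition~\ref{bootstrap}. As $\theta<1$, the function $U$ is holomorphic near the set $\{|\Im x_1|\le\sigma,\ x_2\in\RR\}$.

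If $y\in\RR^2$ satisfies $|\<e_j,y\>|<\sigma$ for all $j$, then $\sum|k||\hV_k|e^{|\<k,y\>|}<\infty$. By \eqref{hierarchy}, Lemma~\ref{division} and induction, $\sum_k|\hat F_{n,k}|e^{|\<k,y\>|}<\infty$ for all $n$. In particular, the coefficients of $F$ are holomorphic for
\begin{equation}\label{tube}
|\Im x_1|<\sigma,\qquad|\Im x_2|<(1-\theta)\sigma.
\end{equation}

Expand $F=G_0p_2^W+G_1p_2^{W-1}+\cdots$ in powers of $p_2$, with $G_0\ne0$. The two highest orders of \eqref{split} are
\[
\partial_{x_2}G_0=0,\qquad \partial_{x_2}G_1+DG_0=\partial_{x_1}U\,\partial_{p_1}G_0.
\]
Averaging the second equation over $x_2$ gives $DG_0=0$. By Lemma~\ref{onedim}, $G_0=\phi(h)$ for a polynomial $\phi$. If $\phi$ is constant, then $W$ is even, and we can lower $W$ by subtracting $\phi\cdot(2H)^{W/2}$ from $F$. Since $F\notin\RR[H]$, after finitely many such steps we have an integral, still holomorphic in \eqref{tube}, such that
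\begin{equation}\label{top}
\partial_{p_2}^WF=W!\,\phi(h),\qquad\phi'\not\equiv0.
\end{equation}

\begin{lemma}\label{reflection}
Let $z$ be a pole of $v$ with $|\Im z|=\sigma$. Then $U(z+\xi,x_2)=U(z-\xi,x_2)$ for all real $x_2$ and small $\xi$.
\end{lemma}

\begin{proof}
\emph{Step 1: regularization.} Let $\nu\ge1$ be the order of the pole. Put $x_1=z+\tau^2$, and use $h$ as a coordinate in place of $p_1$. For small $(\tau,h)$ we can choose the branch
\[
p_1=\sqrt{2h-2v(z+\tau^2)}=\tau^{-\nu}a(\tau,h),
\]
with $a$ holomorphic and $a(0,0)\ne0$. With $\tau$ as the independent variable, the equations of motion are
\[
\frac{dh}{d\tau}=-2\tau\,\partial_{x_1}U,\qquad
\frac{dx_2}{d\tau}=\frac{2\tau^{\nu+1}p_2}{a},\qquad
\frac{dp_2}{d\tau}=-\frac{2\tau^{\nu+1}\partial_{x_2}U}{a}.
\]
They are holomorphic near $(\tau,h,x_2,p_2)=(0,0,x_2^0,0)$, for any real $x_2^0$.

Use as coordinates $\tau$ and the initial values at $\tau=0$, ranging over a small polydisc. By \eqref{tube}, $F$ is holomorphic on the part of this polydisc where $\tau$ lies in some smaller open disc, and there it does not depend on $\tau$. So $F$ extends holomorphically to the whole polydisc. The extension is a first integral and satisfies \eqref{top}.

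\emph{Step 2: $U$ does not branch in complex time.} Let $\ell=\nu+2$ and
\[
t=\int_0^\tau\frac{2\eta^{\nu+1}}{a(\eta,h)}\,d\eta .
\]
Then $t=s^\ell$, where $(s,h)$ is a holomorphic coordinate system at the origin of the $(\tau,h)$-plane, and $s=0$ exactly when $\tau=0$. At fixed $h$ we have $dt=dx_1/p_1$. Hence $dt\wedge dh=dx_1\wedge dp_1$ for $\tau\ne0$.

In the canonical variables $(t,h,x_2,p_2)$ the Hamiltonian is $h+\frac12p_2^2+U$. Multiplying the equation $\{F,H\}=0$ by $\ell t$, we get
\begin{equation}\label{ins}
(1+\partial_hU)\,s\partial_sF-s\partial_sU\,\partial_hF+\ell s^\ell\big(p_2\partial_{x_2}F-\partial_{x_2}U\,\partial_{p_2}F\big)=0.
\end{equation}
Expand
\[
F=\sum_{j\ge0} f_j(h,x_2,p_2)s^j,\qquad U=\sum_{j\ge0} u_j(h,x_2)s^j.
\]
Here $u_0=U(z,x_2)$ does not depend on $h$.

Suppose that $(f_j,u_j)\ne(0,0)$ for some $j$ not divisible by $\ell$, and take the least such $j$. If two indices add up to $j$ or to $j-\ell$, one of them is not divisible by $\ell$. So the only products that contribute to the coefficient of $s^j$ in \eqref{ins} have indices $j$ and $0$. This coefficient gives
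\[
f_j=u_j\,\partial_hf_0.
\]
Apply $\partial_{p_2}^W$. By \eqref{top}, the result is $0=W!\,u_j\phi'(h)$. Thus $u_j=0$ and $f_j=0$, a contradiction. We conclude that $U$ is a holomorphic function of $(t,h,x_2)$.

\emph{Step 3: the symmetry.} Fix $x_2=x_2^0$. If $U(\cdot,x_2^0)$ is constant there is nothing to prove. Otherwise
\[
U(x_1,x_2^0)=\tilde U(t(x_1,h),h),
\]
with $\tilde U$ holomorphic and $\tilde U(\cdot,0)$ nonconstant. Differentiate in $h$ at fixed $x_1$, and then set $h=0$ for the rest of the proof. We find that $\partial_ht=-\partial_h\tilde U/\partial_t\tilde U$ is a meromorphic function of $t$ near $0$. So is its derivative with respect to $t$, which equals
\[
p_1\partial_{x_1}\partial_ht=p_1\partial_h(1/p_1)=-p_1^{-2}.
\]
But $|p_1|^{-2}$ is comparable to $|t|^{2\nu/(\nu+2)}$. The exponent lies strictly between $0$ and $2$, so it equals $1$.

Thus $(dx_1/dt)^2=p_1^2$ has a simple pole in $t$. Integrating, we get $x_1-z=\sqrt t\,b(t)$ with $b$ holomorphic and $b(0)\ne0$. It follows that $t$, and hence $U(x_1,x_2^0)$, is a holomorphic function of $(x_1-z)^2$.
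\end{proof}

Apply the lemma at $z_0$ and at $\bar z_0$. Each $U_{[\beta]}$ is an entire function of $x_1$ which is even about both points. It therefore has the period $2(z_0-\bar z_0)=4i\sigma$. A finite sum of exponentials $e^{ik_1x_1}$ with real $k_1$ has such a period only if it is constant. So $U$ does not depend on $x_1$, which contradicts \eqref{partner}.

\subsection{Entire potentials}\label{sec:entire}

Assume now that $\sigma=\infty$. We look for points where $v$ is much larger than $U$, and where $v$ and a harmonic of $U$ behave like single exponentials.

\subsubsection{Choice of the points}

For a convex function $\varphi$, we denote its right derivative by $\varphi'$.

\begin{lemma}\label{growth}
Consider finitely many convex functions on $\RR$ tending to $+\infty$ at $+\infty$. There is a sequence $y\to+\infty$ along which each of them satisfies
\[
\varphi'(y)\le\varphi(y)^2,\qquad\varphi\big(y+s/\varphi'(y)\big)-\varphi(y)\to s,
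\]
the convergence being locally uniform in $s\in\RR$.
\end{lemma}

\begin{proof}
Choose $y_0$ with $\varphi(y_0)>0$ and $c_0=\varphi'(y_0)>0$. Since $\int_{y_0}^\infty\varphi'/\varphi^2<\infty$, the first property fails only on a subset of $[y_0,\infty)$ of finite measure.

Fix $n$ and let $\rho=1+1/n$. Divide $[y_0,\infty)$ into the intervals on which $c_0\rho^l\le\varphi'<c_0\rho^{l+1}$, $l\ge0$. From the $l$-th interval remove the points within $n/(c_0\rho^l)$ of an endpoint. The removed set has finite measure. If $y$ remains, then $\varphi'$ varies by a factor at most $\rho$ within distance $n/\varphi'(y)$ of $y$. It suffices to take the $n$-th term of the sequence larger than $n$ and outside the exceptional sets of all the functions.
\end{proof}

We apply the lemma to the logarithms of
\[
M_j(y)=\max_{\Im z=y}|v_j(z)|,\qquad\mu_j(y)=\max_{k\in S\setminus L_j}|\hV_k|e^{-y\<k,e_j\>},\qquad 1\le j\le m.
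\]
These logarithms are convex. They are even, because $V$ is real. They tend to $+\infty$: for $\mu_j$ this follows from \eqref{partner} and $S=-S$, and for $M_j$ from
\begin{equation}\label{cauchy}
|\hV_k|e^{|y||k|}\le M_j(y),\qquad k\in L_j.
\end{equation}
Passing to a subsequence and renumbering, assume that $M_1(y)\ge M_j(y)$ for all $j$. All limits below are taken along this sequence. Put
\[
M=M_1(y),\quad\mu=\mu_1(y),\quad A=(\log M_1)'(y),\quad B=(\log\mu_1)'(y).
\]
By \eqref{cauchy}, convexity and Lemma~\ref{growth},
\begin{equation}\label{gap}
\mu\le\max_jM_j(\theta y)\le CM^\theta,\qquad c\le A,B\le C(\log M)^2.
\end{equation}

Choose $z$ with $\Im z=y$ and $|v(z)|=M$. The functions $e^{i\zeta}v(z+\zeta/A)/v(z)$ equal $1$ at $\zeta=0$. By Lemma~\ref{growth} they are bounded by $1+o(1)$ on compact sets. By Montel's theorem and the maximum principle,
\begin{equation}\label{flat}
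v(z+\zeta/A)/v(z)\to e^{-i\zeta}\quad\text{locally uniformly.}
\end{equation}

The function $\log\mu_1$ is locally a maximum of finitely many affine functions. So the maximum defining $\mu$ is attained at a vector of the form $(-B,\beta)$. This vector lies on one of the lines $L_2,\dots,L_m$, hence $c\le|\beta|\le CB$.

Any other term of $U_{[\beta]}$ has frequency $(-\delta B,\beta)$, where $\delta\ne1$ belongs to a fixed finite set. Let $\mu'$ be its modulus at $(z,0)$. For every fixed real $s$ we have
\[
\mu'e^{\delta s}\le\mu_1(y+s/B)=\mu e^{s+o(1)}.
\]
Therefore $\mu'=o(\mu)$. At the point $(z,0)$ we get, for each $l\geq0$,
\begin{equation}\label{flatU}
|U_{[\beta]}|=(1+o(1))\mu,\qquad(i\partial_{x_1})^lU_{[\beta]}=(1+o(1))B^lU_{[\beta]}.
\end{equation}

\subsubsection{A lower bound}

Let $z_*$ be the point with coordinates $x_1=z$, $x_2=0$, $p_1=\sqrt{-2v(z)}$. It lies on $\{h=0\}$. On this level $D$ acts as $p_1(x_1)\,d/dx_1$, where $p_1(x_1)=\sqrt{-2v(x_1)}$. By \eqref{flat},
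\[
(i\partial_{x_1})^lp_1(z)=(1+o(1))(A/2)^lp_1(z).
\]

Fix $K\ge0$. On $\{h=0\}$, the function $(iD)^KU_{[\beta]}$ is a sum, with positive coefficients, of products of $K$ factors of the form $(i\partial_{x_1})^lp_1$ and one factor of the form $(i\partial_{x_1})^lU_{[\beta]}$. Since $A$ and $B$ are both positive, the main terms of these products have the same argument. Thus, up to a factor $1+o(1)$, the sum can be computed as if $p_1$ and $U_{[\beta]}$ were exact exponentials. Using \eqref{flatU}, we find
\begin{equation}\label{lower}
|D^KU_{[\beta]}(z_*)|=(1+o(1))\,(2M)^{K/2}\mu\prod_{l=0}^{K-1}\Big(B+\frac{lA}2\Big)\ge cM^{K/2}\mu.
\end{equation}

\subsubsection{Linearization over the integrable system}

Let $G$ be a function on $\TT$, possibly depending on $y$, with values in a fixed finite-dimensional space. We write $G\prec X$ if, for every $l$,
\[
\sum_k(1+|k|)^l|\hat G_k|e^{y|k_1|}\le M^{o(1)}X.
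\]
Such bounds can be multiplied. They are preserved by differentiation in $x$ and by discarding Fourier modes, and they imply $|G(z,0)|\le M^{o(1)}X$. We claim that
\begin{equation}\label{sizes}
v\prec M,\qquad U\prec\mu.
\end{equation}
Indeed, Lemma~\ref{growth} with $s=1$ bounds $|\hV_k|e^{y|k_1|}$ by $3Me^{-|k_1|/A}$ on $L_1$, and by $3\mu e^{-|k_1|/B}$ on the other lines. Summation over a line not orthogonal to $L_1$ costs a power of $A$ or $B$, which is $M^{o(1)}$ by \eqref{gap}. A line orthogonal to $L_1$ contributes a constant.

Define
\[
R_n=\frac1{n!}\big(p_1^{-1}\partial_{p_1}\big)^nF_0,\qquad E_n=F_n-v^nR_n\qquad(n\ge0).
\]
These are Laurent polynomials in $p$ which do not depend on $y$. We have $E_0=0$, and \eqref{hierarchy} gives
\[
\<p,\nabla_xE_{n+1}\>=\<\nabla V,\nabla_pE_n\>+v^n\<\nabla U,\nabla_pR_n\>.
\]
Lemma~\ref{division} controls the nonzero modes of $E_{n+1}$, and its mean is a constant. By \eqref{sizes} and induction,
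\begin{equation}\label{En}
E_n\prec M^{n-1}\mu.
\end{equation}

For $n>N/2$ we have $E_n=-v^nR_n$. Evaluating \eqref{En} at $(z,0)$ and using \eqref{gap}, we get $R_n=0$. This means that $F_0$ contains no odd power of $p_1$. So $F_0=\Phi(p_1^2/2,p_2)$ for a polynomial $\Phi$, and Taylor's formula gives
\[
F=\Phi(h,p_2)+E,\qquad E=\sum_{1\le n\le N/2}E_n.
\]
Here $E_n$ is a homogeneous polynomial of degree $N-2n$ in $p$. Substituting in \eqref{split}, we obtain
\begin{equation}\label{linearized}
(D+p_2\partial_{x_2})\big(F-U\,\partial_h\Phi\big)=\Psi(h,p_2)\,\partial_{x_2}U+Q,
\end{equation}
where
\[
\Psi=\partial_{p_2}\Phi-p_2\partial_h\Phi,\qquad Q=\<\nabla U,\nabla_pE\>.
\]

We have $p_1\Psi(p_1^2/2,p_2)=(p_1\partial_{p_2}-p_2\partial_{p_1})F_0$, so $\Psi\ne0$ by (H2). If $h$ is given degree $2$, then $\Psi$ is homogeneous of degree $N-1$. Hence
\begin{equation}\label{Psi}
\Psi=h^{\ell}\Psi_1,\qquad\Psi_1(0,p_2)=c_1p_2^K,\qquad c_1\ne0,\quad K+2\ell=N-1.
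\end{equation}

\subsubsection{The resonance condition}

Equation \eqref{linearized} is a cohomology equation over the flow of $h+\frac12p_2^2$. On the harmonic $\beta$ its operator is $D+i\beta p_2$. The analogue of \eqref{FC} is obtained by setting $p_2=iD/\beta$. More precisely, for a polynomial $G=\sum_lG^{(l)}(x,p_1)p_2^l$ put
\[
\mathcal RG=\sum_l(iD/\beta)^lG^{(l)}.
\]
Then $\mathcal R\big((D+i\beta p_2)G\big)=0$. Since $D$ commutes with multiplication by $h$, equation \eqref{linearized} yields
\begin{equation}\label{resonance}
i\beta\,h^\ell\,\Psi_1(h,iD/\beta)\,U_{[\beta]}=-\mathcal RQ_{[\beta]}.
\end{equation}

Say that a polynomial in $p$ has weight $w$ if, for each $j$, its part of degree $j$ is $\prec\mu^2M^{(w-j)/2}$. By \eqref{sizes} and \eqref{En}, $Q_{[\beta]}$ has weight $N-3$. Taking the coefficient of $p_2^l$ lowers the weight by $l$. Applying $D$ raises it by one, because $v'\prec M$. As $|\beta|\ge c$, the polynomial $\mathcal RQ_{[\beta]}$ has weight $N-3$.

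Let $x=(z,0)$ and $|p_1|=2\sqrt M$. Then the right-hand side of \eqref{resonance} is bounded by $\mu^2M^{(N-3)/2+o(1)}$, and $|h|\ge M$. By \eqref{Psi},
\[
\big|\Psi_1(h,iD/\beta)U_{[\beta]}\big|\le\mu^2M^{K/2-1+o(1)}.
\]
The function on the left is a polynomial in $p_1$, so the same bound holds for $|p_1|\le2\sqrt M$. In particular it holds at $z_*$, where $h=0$ and the function equals $c_1(i/\beta)^KD^KU_{[\beta]}$. Since $|\beta|\le M^{o(1)}$, we conclude that
\[
|D^KU_{[\beta]}(z_*)|\le\mu^2M^{K/2-1+o(1)}.
\]
Together with \eqref{lower} this gives $\mu\ge M^{1-o(1)}$, contrary to \eqref{gap}. Proposition~\ref{twodim} is proved. \qed

\section{Extending the proof to any number of degrees of freedom}\label{sec:higher}

Let $d$ be arbitrary, and let $P\ne0$ be a subspace spanned by vectors of $\Gamma^*$. Write $p=p'+p''$ with $p'\in P$ and $p''\perp P$. For a function $G$, let $G_P$ be the sum of its Fourier modes with $k\in P$. The averaged Hamiltonian
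\[
H^P=\tfrac12|p'|^2+V_P
\]
is a natural system on the flat torus with dual lattice $\Gamma^*\cap P$.

\begin{proposition}\label{averaging}
Suppose that every polynomial integral of this system is a polynomial in $H^P$. Then the leading part $F_0$ of any polynomial integral $F$ of $H$ is a polynomial in $|p'|^2$ and $p''$.
\end{proposition}

\begin{proof}
We may assume $P\ne\RR^d$. The projection of $\Gamma^*$ to $P^\perp$ is a lattice. So there is $\omega\in P^\perp$ with $|\<k,\omega\>|\ge c|k|^{-d}$ for all $k\in\Gamma^*\setminus P$. For every $\lambda$, the function $F^\lambda(x,p)=F(x,p+\lambda\omega)$ commutes with $\lambda\<\omega,p\>+H$.

We work with formal Laurent series in $\lambda^{-1}$ with coefficients in $C^\infty(\TT)[p]$, and with the bracket $\{f,g\}=\<\nabla_xf,\nabla_pg\>-\<\nabla_pf,\nabla_xg\>$. By total degree we mean the degree in $(p,\lambda)$. If $F$ has degree $N$, then $F^\lambda$ has total degree $N$, and its part of total degree $N$ is $F_0(p+\lambda\omega)$.

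We first carry out the usual formal averaging. Consider a series
\[
\lambda\<\omega,p\>+\tfrac12|p|^2+\sum_{j\ge0}\lambda^{-j}Y_j,\qquad\deg_pY_j\le j,
\]
in which $Y_j=(Y_j)_P$ for $j<n$. By the choice of $\omega$, the equation $\<\omega,\nabla_x\chi\>=(Y_n)_P-Y_n$ has a smooth solution with $\deg_p\chi\le n$. The operator $\lambda^{-n-1}\{\chi,\cdot\}$ lowers the total degree by at least two. Its exponential preserves the form of the series, leaves $Y_0,\dots,Y_{n-1}$ unchanged, and replaces $Y_n$ by $(Y_n)_P$.

Composing these maps for $n=0,1,\dots$, we get a Poisson automorphism $\mathcal T$ such that $\mathcal T-\operatorname{Id}$ lowers the total degree and
\[
\mathcal N:=\mathcal T\big(\lambda\<\omega,p\>+H\big)=\lambda\<\omega,p\>+\tfrac12|p''|^2+\tilde H.
\]
Here $\tilde H=\tilde H_P=H^P+O(\lambda^{-1})$, and $\tilde H-\frac12|p'|^2$ has total degree at most zero. Both $\tilde H$ and the components of $p''$ commute with $\mathcal N$.

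Now let $G=\lambda^jG_j+\lambda^{j-1}G_{j-1}+\cdots$ be any series of total degree at most $N$ which commutes with $\mathcal N$. The two highest orders in $\lambda$ give
\[
\<\omega,\nabla_xG_j\>=0,\qquad\<\omega,\nabla_xG_{j-1}\>+\{G_j,\tfrac12|p''|^2+H^P\}=0.
\]
The first equation says that $G_j=(G_j)_P$. The modes in $P$ of the second then give $\{G_j,H^P\}=0$. Apply the hypothesis to the coefficient of each monomial in $p''$. We get $G_j=\phi_j(H^P,p'')$ for a polynomial $\phi_j$, whose degree is at most $N-j$ if its first variable is given degree $2$.

The series $G-\lambda^j\phi_j(\tilde H,p'')$ again commutes with $\mathcal N$ and has total degree at most $N$, and it begins with a lower power of $\lambda$. Iterating, we obtain $G=\sum_j\lambda^j\phi_j(\tilde H,p'')$. So the part of $G$ of total degree $N$ depends on $p'$ only through $|p'|^2$.

For $G=\mathcal TF^\lambda$ this part is $F_0(p+\lambda\omega)$. Its coefficient of $\lambda^0$ is $F_0(p)$.
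\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F_0$ be the leading part of a polynomial integral $F$. Let $\mathcal G$ be the group of orthogonal maps preserving $F_0$, and let $\mathfrak g\subset\Lambda^2\RR^d$ be its Lie algebra.

If $a\in S$, Lemma~\ref{onedim} allows us to apply Proposition~\ref{averaging} with $P=\RR a$. So $\mathcal G$ contains the reflection in $a^\perp$. If $a,b\in S$ are neither parallel nor orthogonal, Proposition~\ref{twodim} allows us to apply it to their span. So $\mathfrak g$ contains the bivector $a\wedge b$.

We claim that $\Lambda^2P_j\subset\mathfrak g$ for $j\ge1$. Suppose that $\Lambda^2P\subset\mathfrak g$ for a nonzero subspace $P\ne P_j$ spanned by elements of $S_j$. This is trivially true when $P$ is a line. Since $S_j$ is connected, there are non-orthogonal vectors $a\in S_j\cap P$ and $b\in S_j\setminus P$. Let $b''$ be the component of $b$ orthogonal to $P$. Then $a\wedge b''\in\mathfrak g$. Conjugating by $SO(P)$ and taking linear combinations, we get $P\wedge b''\subset\mathfrak g$. Hence $\Lambda^2(P+\RR b)\subset\mathfrak g$, and the claim follows by induction.

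Thus $\mathcal G$ contains $O(P_1)\times\dots\times O(P_r)$. It follows that $F_0$ is a polynomial in $\frac12|\pi_1p|^2,\dots,\frac12|\pi_rp|^2$ and $\pi_0p$. Subtract from $F$ the same polynomial in $H_1,\dots,H_r$ and $\pi_0p$. The difference is an integral of lower degree, and we conclude by induction on the degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equivalence}]
Property $(A)$ says that $P_1,\dots,P_r$ are lines, that is, $r+\dim P_0=d$. In that case the functions $\frac12|\pi_jp|^2+\eps V_j$ and the coordinates of $\pi_0p$ give $(B)$ and $(C)$. If $(A)$ fails, then $r+\dim P_0<d$, and $(C)$ fails by Theorem~\ref{main}.

It remains to show that $(B)$ implies $(A)$. Let $\sum\eps^nG_n$ be a formal integral, and let $G_{n,j}$ be the part of degree $j$ of the Taylor series of $G_n$ at $p=0$. For each $N$, the functions $F_n=G_{n,N-2n}$ satisfy \eqref{hierarchy}. So their sum is a polynomial integral, whose part of degree $N$ is $G_{0,N}$. By Theorem~\ref{main}, $G_{0,N}$ is independent of $x$ and invariant under $O(P_1)\times\dots\times O(P_r)$. Since $G_0$ is analytic, it has the same two properties. At most $r+\dim P_0$ such functions can be functionally independent, so $(B)$ forces $r+\dim P_0=d$.
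\end{proof}

\begin{thebibliography}{DKT12}

\bibitem[Bia87]{Bialy}
M.~L. Bialy.
\newblock First integrals that are polynomial in momenta for a mechanical system on a two-dimensional torus.
\newblock {\em Funct. Anal. Appl.}, 21:310--312, 1987.

\bibitem[CFV99]{CFV}
O.~A. Chalykh, M.~V. Feigin, and A.~P. Veselov.
\newblock Multidimensional Baker--Akhiezer functions and Huygens' principle.
\newblock {\em Comm. Math. Phys.}, 206:533--566, 1999.

\bibitem[DK00]{DK}
N.~V. Denisova and V.~V. Kozlov.
\newblock Polynomial integrals of reversible mechanical systems with a two-dimensional torus as the configuration space.
\newblock {\em Sb. Math.}, 191:189--208, 2000.

\bibitem[DKT12]{DKT}
N.~V. Denisova, V.~V. Kozlov, and D.~V. Treshchev.
\newblock Remarks on polynomial integrals of higher degrees for reversible systems with toral configuration space.
\newblock {\em Izv. Math.}, 76:907--921, 2012.

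\bibitem[dlL96]{dlL}
R.~de~la Llave.
\newblock On necessary and sufficient conditions for uniform integrability of families of Hamiltonian systems.
\newblock In {\em International Conference on Dynamical Systems (Montevideo, 1995)}, Pitman Res. Notes Math. Ser. 362, pages 76--109. Longman, 1996.

\bibitem[dlLS22]{dlLS}
R.~de~la Llave and M.~Saprykina.
\newblock Noncommutative coboundary equations over integrable systems.
\newblock arXiv preprint, May 2022.

\bibitem[FKT92]{FKT}
J.~Feldman, H.~Kn\"orrer, and E.~Trubowitz.
\newblock There is no two-dimensional analogue of Lam\'e's equation.
\newblock {\em Math. Ann.}, 294:295--324, 1992.

\bibitem[Koz96]{Kozlov}
V.~V. Kozlov.
\newblock {\em Symmetries, Topology and Resonances in Hamiltonian Mechanics}.
\newblock Springer, Berlin, 1996.

\bibitem[KT89]{KT}
V.~V. Kozlov and D.~V. Treshchev.
\newblock On the integrability of Hamiltonian systems with toral position space.
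\newblock {\em Math. USSR-Sb.}, 63:121--139, 1989.

\bibitem[Mac38]{Mac}
A.~J. Macintyre.
\newblock Wiman's method and the ``flat regions'' of integral functions.
\newblock {\em Quart. J. Math.}, 9:81--88, 1938.

\bibitem[Poi92]{Poincare}
H.~Poincar\'e.
\newblock {\em Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, volume~1.
\newblock Gauthier-Villars, Paris, 1892.

\end{thebibliography}

\end{document}
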